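\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\mN}{\mathcal N}
\newcommand{\mW}{\mathcal W}
\newcommand{\mL}{\mathcal L}
\newcommand{\mE}{\mathcal E}
\newcommand{\ee}{\mathbf e}
\newcommand{\lo}{\psi^{\mathrm{lo}}}
\newcommand{\dep}[1]{\langle #1\rangle}
\newcommand{\fn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
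\renewcommand{\Im}{\operatorname{Im}}

\title{Escape of mass for the nonlinear Anderson model on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation on $\Z$ with an i.i.d.\ potential at large disorder. For almost every potential we construct an exponentially localized initial datum for which a fixed amount of mass leaves every bounded set and never returns. Hence the orbit is not precompact in $\ell^2$, and all its moments tend to infinity. The transport is driven by four strongly excited sites, which move like two weakly coupled pendulums. Each passage along a separatrix gives the rest of the lattice an exponentially small kick. We show that the passages can be chosen so that the kicks build nonlinear bound states farther and farther away, while the remaining radiation stays localized for all times.
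\end{abstract}

\tableofcontents

\section{Introduction and main result}

We consider the nonlinear Anderson model
\begin{equation}\label{NAM}
i\dot\psi_n=(H\psi)_n+\beta|\psi_n|^2\psi_n,
\qquad
(H\psi)_n=V_n\psi_n-\e(\psi_{n+1}+\psi_{n-1}),
\qquad n\in\Z,
\end{equation}
where the $V_n$ are independent, identically distributed random variables, $\e>0$ and $\beta\in\R$. The equation describes light in disordered arrays of waveguides and condensates in random potentials. It conserves the mass $\sum|\psi_n|^2$ and is globally well posed in $\ell^2(\Z)$.

For $\beta=0$ there is no transport. The spectrum of $H$ is almost surely pure point \cite{KS}. By the RAGE theorem, this is equivalent to saying that every solution in $\ell^2$ satisfies
\begin{equation}\label{RAGE}
\lim_{R\to\infty}\ \sup_{t}\sum_{|n|>R}|\psi_n(t)|^2=0 .
\end{equation}
Whether localization survives a nonlinearity has been asked since the work of Fr\"ohlich, Spencer and Wayne \cite{FSW}. Wang and Zhang \cite{WZ} take \eqref{RAGE} as the definition of localization for $\beta\ne0$, and state its validity for general data as an open problem. The survey \cite{FKS} is devoted to the question whether a localized wave packet can spread indefinitely. The available evidence is of two kinds.
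\begin{itemize}
\item The theorems are on the side of localization. There are localized periodic \cite{AF} and quasi-periodic \cite{BW} solutions. For weak nonlinearity, general data stay localized for long, finite times \cite{WZ,CSZ,SPL}, and the second moment grows at most like a small power of $t$ \cite{CS}. The maximum of a wave packet does not decay if the amplitude is large \cite{KKFA}, and it cannot decay like a power in the models of \cite{DGHH}.
\item Simulations show subdiffusive spreading \cite{PS,FKSk}. Basko \cite{Ba} explains transport, at a physical level of rigor, as Arnold diffusion driven by rare chaotic spots made of a few resonant sites.
\end{itemize}
Orbits that carry energy along an infinite lattice have been constructed for chains of pendulums with specially chosen couplings \cite{KLS,GG}. We know of no published construction of a solution of \eqref{NAM} that violates \eqref{RAGE}.

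\subsection{Main result}

\begin{theorem}\label{thm:main}
Let the $V_n$ have a bounded density supported in $[0,1]$. There exists $\e_0>0$ with the following property. For every $\e\in(0,\e_0]$ and every $\beta\neq0$ there is $m>0$ such that, for almost every $V$, equation \eqref{NAM} has a solution with
\[
\sup_{n}\e^{-|n|/2}|\psi_n(0)|<\infty
\]
and
\begin{equation}\label{escape}
\liminf_{t\to+\infty}\sum_{|n|>R}|\psi_n(t)|^2\ge m\qquad\text{for every }R .
\end{equation}
In particular \eqref{RAGE} fails, the orbit is not precompact in $\ell^2$, and
\[
\lim_{t\to+\infty}\sum_n|n|^p|\psi_n(t)|^2=\infty\qquad\text{for every }p>0 .
\]
\end{theorem}

\begin{remark}
Growth of moments alone is compatible with \eqref{RAGE}, because it can be produced by a vanishing amount of mass. In \eqref{escape} the mass $m$ does not depend on $R$, and the bound holds for all large times. For a linear equation this behavior requires continuous spectrum.
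\end{remark}

\begin{remark}
The proof gives $|\psi_n(t)-\Phi_n(t)|\le C\e^{|n|/2}$ for all $t\ge0$, where $\Phi(t)$ consists of at most two nonlinear bound states, one on each side of the origin. Each is built up to mass $m$, removed, and rebuilt farther away. The two sides take turns.
\end{remark}

\begin{remark}\label{rem:limits}
The datum depends on $V$, and $|\beta|\,\|\psi\|_{\ell^2}^2$ is large. Most of the mass stays on four sites, in agreement with \cite{KKFA}. The theorem does not address typical data, small values of $|\beta|\,\|\psi\|_{\ell^2}^2$, or weak disorder, and it gives no rate of escape.
\end{remark}

\subsection{Main ideas of the proof}

The proof has four steps.
\begin{enumerate}
\item In deep wells of the potential, arbitrarily far away, we connect zero to a stationary state of mass $m$ through stationary states (Section \ref{sec:states}).
\item We show that a half-line can be made to follow these states by kicks at its first site, chosen from finite sets (Sections \ref{sec:game} and \ref{sec:steer}).
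\item We construct symbolic dynamics for a core of four sites (Section \ref{sec:core}).
\item We prove that the action of the core on the other sites is such a sequence of kicks, up to admissible errors (Section \ref{sec:approx}).
\end{enumerate}

The main difficulty is in step 2. The kicks have a fixed size and go on forever, while their effect at distance $n$ is only about $\e^n$. If their errors accumulated in some Anderson mode, the nonlinear terms would soon exceed anything the kicks can correct. We prevent this with a balancing game, which makes the Fourier integrals of the errors grow sublinearly in time, uniformly in the frequency. For such a signal, removing the resonant frequencies costs very little. In step 4 the difficulty is that the core rotates far outside the spectrum of $H$, so that the kicks are exponentially small. We compute them in complex time.

Several ingredients have antecedents. The picture of a chaotic spot acting on distant modes is Basko's \cite{Ba}. Steering slow variables by the choice of an itinerary in a horseshoe is the mechanism of Gelfreich and Turaev \cite{GT}. The use of a large parameter to reduce a few resonant modes to two weakly coupled pendulums, followed by Melnikov's method, is as in \cite{BGGH}. The game is a multiscale variant of Blackwell's approachability \cite{Bl}. Moving a source to the end of a chain by differentiation is the flatness method of control theory \cite{FLMR}. For complex time and exponentially small effects see \cite{GL}.

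\medskip
\noindent\textbf{Normalization.} Multiplying $\psi$ by a constant, we get $|\beta|=1$. The substitution $\psi_n\mapsto(-1)^n\overline{\psi_n}$ changes $(V,\beta)$ into $(-V,-\beta)$, and a factor $e^{ict}$ shifts $V$. We therefore assume that $|V_n|\le1$, that $0$ is in the support of the law, and that the equation is
\begin{equation}\label{eq}
\dot\psi=-iH\psi+i\mN(\psi),\qquad \mN(\psi)_n=|\psi_n|^2\psi_n .
\end{equation}
We write $H_I$ for the restriction of $H$ to $I\subset\Z$, and $\ee_n$ for the standard basis. In Sections \ref{sec:states} and \ref{sec:steer}, constants $C$ depend at most on the law of $V_n$.

\section{Stationary states in distant wells}\label{sec:states}

In this section the lattice is $\{1,2,\dots\}$. Let $G_I(n,n';z)$ be the kernel of $(H_I-z)^{-1}$.

\subsection{Two properties of the potential}

\begin{lemma}\label{lem:green}
Almost surely, for all large $N$, all intervals $I\subset[1,N]$, all $n,n'\in I$ and all $|z|\le20$,
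\begin{equation}\label{green}
|G_I(n,n';z)|\le N^{12}(C\e)^{|n-n'|}\min\{1,\dist(z,\spec H_I)\}^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
We use fractional moments \cite{AM}. For $n\le n'$ and nonreal $z$,
\[
G_I(n,n';z)=G_I(n,n;z)\prod_{j=n+1}^{n'}\e\,G_{I\cap[j,\infty)}(j,j;z).
\]
The diagonal factor with index $j$ has the form $(V_j-\zeta_j)^{-1}$, with $\zeta_j$ independent of $V_n,\dots,V_j$. Integrating in $V_n,V_{n+1},\dots$ in this order gives $\mathbb E|G_I|^{1/2}\le C(C\e)^{|n-n'|/2}$. There are at most $N^4$ triples $(I,n,n')$. By Markov's inequality and the Borel--Cantelli lemma, for large $N$ they all satisfy
\[
\int_{|z|\le21}|G_I(n,n';z)|^{1/2}\,d^2z\le N^6(C\e)^{|n-n'|/2}.
\]
Since $|G_I|^{1/2}$ is subharmonic off the spectrum, \eqref{green} follows from the mean value inequality.
\end{proof}

Let $\lambda$ be a large even integer. It is an absolute constant, fixed in Section \ref{sec:steer}. Let $v_1<v_2$ satisfy $\mathbb P(V_n\le v_1)=1/4$ and $\mathbb P(V_n\ge v_2)=1/2$. If $N$ is a power of $\lambda$, put
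\[
\ell=N/\lambda^2,\qquad b=\lfloor\tfrac14\log_2\ell\rfloor,\qquad W=(2N/\lambda,\,2N/\lambda+3\ell],
\]
and split $W$ into consecutive intervals $W^-,W^0,W^+$ of length $\ell$. We say that $N$ is \emph{good} if
\begin{itemize}
\item[(W1)] $\min\spec H_{[1,N]\setminus W^0}\ge\min\spec H_{W^0}+\ell^{-2}$;
\item[(W2)] $W^0$ contains a site with $V_n\le v_1$, and each of $W^\pm$ contains $2b+1$ consecutive sites with $V_n\ge v_2$.
\end{itemize}

\begin{lemma}
Every large power of $\lambda$ is good with probability at least $1/(30\lambda^2)$.
\end{lemma}

\begin{proof}
The probability of (W2) tends to one, because $2^{-2b-1}\ge\ell^{-1/2}/2$. Let $F(E)=\mathbb P(\min\spec H_{W^0}\le E)$. Wegner's estimate \cite{We} says that $\spec H_{W^0}$ meets an interval of length $h$ with probability at most $C\ell h$. Thus $F$ is $C\ell$-Lipschitz. Choose $E_*$ with $F(E_*)=1/(10\lambda^2)$.

Cover $[1,N]$ by at most $3\lambda^2$ intervals $W_i$ of length $\ell$ that overlap by halves. A partition of unity $\sum\chi_i^2=1$ with Lipschitz constants $C/\ell$ gives
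\[
\min\spec H_{[1,N]\setminus W^0}\ge\min\spec H_{[1,N]}\ge\min_i\min\spec H_{W_i}-C\ell^{-2}.
\]
So the left side is below $E_*+\ell^{-2}$ with probability at most $3\lambda^2(F(E_*)+C/\ell)\le1/2$. It is independent of $V|_{W^0}$. Hence (W1) has probability at least $F(E_*)/2$.
\end{proof}

By Fatou's lemma, infinitely many $N$ are good with positive probability. We can therefore fix a deterministic $N_*$ such that, with positive probability, \eqref{green} holds for all $N\ge N_*$ and infinitely many $N$ are good. We call such potentials \emph{favorable}.

Let $N_0\ge N_*$ be a power of $\lambda$, to be chosen large, and put
\[
N_l=\lambda^lN_0,\qquad \La_l=\e^{-N_l},\qquad \B_l=[1,N_{l+1}].
\]
A \emph{level} $L\ge1$ is good if $N_{L+1}$ is good. We take $\e_0$ so small, depending on $\lambda$, that the constants $C$ of Sections \ref{sec:states} and \ref{sec:steer} satisfy $C^{\lambda^2}\le1/\e$. Then
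\begin{equation}\label{scales}
C^{N_{l+1}}\le\La_{l-1},\qquad \La_l=\La_{l-1}^\lambda .
\end{equation}

\subsection{A chain of stationary states}

\begin{lemma}\label{lem:chain}
Let $V$ be favorable, let $m>0$ be small, depending only on the law, and let $L$ be a large good level. There are pairs $(E^j,\phi^j)$, $0\le j\le j_*\le\La_L^{17}$, with $|E^j|\le3$ and $\phi^j\ge0$ supported in $\B_L$, such that:
\begin{itemize}
\item[(a)] $\phi^0=0$ and $\|\phi^j\|_{\ell^2}^2\le m=\|\phi^{j_*}\|_{\ell^2}^2$;
\item[(b)] $\phi^j_n\le\La_{L-1}\e^{\dist(n,W)}\le\La_L^4\e^n$;
\item[(c)] $\mL_-:=H_{\B_L}-E^j-(\phi^j)^2\ge0$, and $|(\mL_-\phi^j)_n|\le\La_L^{-1}\e^n$;
\item[(d)] $|E^{j+1}-E^j|\le\La_L^{-4}$ and $|\phi^{j+1}_n-\phi^j_n|\le\La_L^{-1}\e^n$;
\item[(e)] $\dist(E^{j_*},\spec H_{\B_l})\ge\La_{l-1}^{-6}$ for all $l>L$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $N=N_{L+1}$. Browder's theorem \cite{Br} says that the fixed points of a continuous family of self-maps of a simplex, indexed by an interval, contain a compact connected set that projects onto the interval. Apply it to the nonnegative unit vectors of $\R^N$ and the maps obtained by normalizing
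\[
v\mapsto(2-H_{\B_L}+\mu v^2)v,\qquad 0\le\mu\le m.
\]
With $\phi=\sqrt\mu\,v$ we get a compact connected set $\Sigma$ of solutions $(E,\phi)$ of
\begin{equation}\label{stat}
H_{\B_L}\phi-\phi^3=E\phi,
\end{equation}
on which the mass ranges over $[0,m]$. Since $v$ is positive, $E$ is the lowest eigenvalue of $H_{\B_L}-\phi^2$. Hence $\mL_-\ge0$ and $-3\le E\le\min\spec H_{W^0}\le v_1$.

\emph{Decay.} If $V_n\ge v_2$ and $m\le(v_2-v_1)/2$, then \eqref{stat} gives $\phi_n\le C\e\max\{\phi_{n-1},\phi_{n+1}\}$. At the midpoints $r_\pm$ of the two runs in (W2) we thus have $\phi_{r_\pm}\le(C\e)^b\le N^{-100}$, for $\e_0$ small. Let $I$ be $[1,r_-)$ or $(r_+,N]$. By (W1) and \eqref{green},
\[
|G_I(n,n';E)|\le N^{20}(C\e)^{|n-n'|}.
\]
Solving \eqref{stat} on $I$, we see that $x=\max_I\phi$ satisfies $x\le N^{-80}+2N^{20}x^3$. As $\Sigma$ is connected and contains a point with $\phi=0$, we have $x\le2N^{-80}$ on $\Sigma$. By a Neumann series, the bound on $G_I$ persists, up to a factor $2$, when a potential of size $3x^2$ is added. Applying this to the potential $-\phi^2$ gives $\phi_n\le(C\e)^{|n-r_\pm|}$ on $I$. Now (b) follows from \eqref{scales} and $W\subset[2N_L,3N_L]$.

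\emph{Discretization.} Take two points of $\Sigma$ with $|E-E'|+|\phi_1-\phi_1'|\le h$. The recursion \eqref{stat} gives $|\phi_n-\phi_n'|\le(C/\e)^nh$, which we use for $n\le r_+$. On $I=(r_+,N]$,
\[
(H_I-E-\phi^2-\phi\phi'-\phi'^2)(\phi-\phi')=\e(\phi-\phi')_{r_+}\ee_{r_++1}+(E-E')\phi',
\]
so that $|\phi_n-\phi'_n|\le N^{22}(C\e)^{n-r_+}(C/\e)^{r_+}h$. In both cases $|\phi_n-\phi'_n|\le\La_L^7h\e^n$. Let $h=\La_L^{-8}$. The projection of $\Sigma$ to the plane $(E,\phi_1)$ is connected and meets at most $Ch^{-2}$ squares of a grid of side $h/4$. A chain of distinct adjacent squares gives pairs that satisfy (a)--(d).

Finally we lower $E^{j_*}$ by at most $\La_L^{-5}$, which preserves (c) and (d). The values excluded by (e) have measure at most $\sum_{l>L}2N_{l+1}\La_{l-1}^{-6}<\La_L^{-5}$, so (e) can be achieved.
\end{proof}

These states need not be linearly stable. We deal with their unstable directions in Lemma \ref{lem:filters}.

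\section{A balancing game}\label{sec:game}

Fix $\tau=1/10$ and $\alpha=1/440$. A finite set $O\subset\C^d$, $d\le3$, is \emph{$C_0$-admissible} if
\[
\max_{c\in O}|c|\le C_0,\qquad \min_{c\in O}\Re(\bar y\cdot c)\le-|y|/C_0\quad\text{for all }y\in\C^d .
\]
At turn $k$ an opponent presents a $C_0$-admissible set $O_k$, and we choose $c_k\in O_k$. The opponent then chooses $m_k:[-10,10]\to\C^d$ with $\|m_k\|_{C^3}\le\theta_0$. Set
\[
\mu_k(\om)=e^{ik\tau\om}\big(c_k+m_k(\om)\big).
\]

\begin{lemma}\label{lem:game}
There are $\theta_0,C>0$, depending only on $C_0$, and a strategy that guarantees
\[
\Big|\sum_{k\in I}\mu_k(\om)\Big|\le C|I|^{1-\alpha}
\]
for every interval $I$ of turns and every $|\om|\le10$.
\end{lemma}

\begin{proof}
\emph{One turn.} We pair $p\in L^{10/9}(-10,10)$ and $X\in L^{10}(-10,10)$ by $\langle p,X\rangle=\Re\int\bar p\cdot X\,d\om$. Let $\pi_j$, $j\in\Z$, be proportional to $(1+|j|)^{-3}$, with sum one, and put
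\[
y_k=\int p(\om)e^{-ik\tau\om}d\om,\qquad
\mathcal S_k(p)=\sum_j\pi_j|y_{k+j}|,\qquad
U_k(p)=\sum_j\Big(\sum_{i\le j}\pi_i-1_{j\ge0}\Big)|y_{k+j}| .
\]
Each $\mathcal S_k$ is a norm. The functions $\mathcal S_k$ and $U_k$ are Lipschitz in $p$, uniformly in $k$, and $U_{k+1}-U_k=|y_k|-\mathcal S_k$. Extend $m_k$ to a $C^3$ function of period $2\pi/\tau$ and expand it in a Fourier series. This gives
\[
|\langle p,\mu_k\rangle-\Re(\bar y_k\cdot c_k)|\le C\theta_0\,\mathcal S_k(p).
\]
Define the cost $\mathcal C_k(p)=\langle p,\mu_k\rangle+(U_{k+1}(p)-U_k(p))/C_0$. For any moves, $|\mathcal C_k|\le C\mathcal S_k$. If $\theta_0$ is small, for each $p$ we have a move that guarantees $\mathcal C_k(p)\le-b_0\mathcal S_k(p)$, where $b_0=1/(2C_0)$. We write $\mathcal C_I,\mathcal S_I,\mu_I$ for the sums over $k\in I$.

\emph{Induction on scales.} Let $T_0$ be a large integer, $T_{l+1}=T_l^{20}$, and $b_l=T_l^{-1/2}$ for $l\ge1$. Divide the turns into consecutive \emph{$l$-blocks} of length $T_l$. We claim that, for every $l$-block $I$ and every $p$, we can play on $I$ so that
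\begin{equation}\label{claim}
\mathcal C_I(p)\le-b_l\mathcal S_I(p),\qquad
\|\mu_{I'}\|_{L^{10}}\le C|I'|^{4/5}\quad\text{for all $l'$-blocks $I'\subset I$, $1\le l'\le l$}.
\end{equation}
This holds for $l=0$. Assume it for $l$, and let $I$ have length $T=T_{l+1}=nT_l$. We may suppose $p\ne0$, since for $p=0$ the strategy of any other $p$ will do.

Put $S=\mathcal S_I(p)$, $a=ST^{-8/5}$ and $\Psi(X)=\frac12\|X\|_{L^{10}}^2$. The derivative $\Psi'$ is Lipschitz from $L^{10}$ to $L^{10/9}$, and $\|\Psi'(X)\|=\|X\|$. Let $X_s$ be the sum of the $\mu_k$ over the first $s$ sub-blocks. On the next sub-block $I_s$, $0\le s<n$, we use the strategy for
\[
p+q_s,\qquad q_s=a(2-s/n)\Psi'(X_s).
\]
We have $\|X_{s+1}-X_s\|\le CT_l$ and $\|q_{s+1}-q_s\|\le CaT_l$. Hence the terms $U_k(p+q_s)$ telescope to those of $\mathcal C_I(p)$, with an error at most $CaT$. Taylor's formula and summation by parts give
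\[
\sum_s\langle q_s,X_{s+1}-X_s\rangle\ge a\Psi(X_n)+\frac an\sum_s\Psi(X_s)-CaTT_l .
\]
For $b=2T^{-1/2}\le b_l$ we also have
\[
b\sum_s\mathcal S_{I_s}(p+q_s)\ge bS-CbaT_l\sum_s\|X_s\|
\ge bS-\frac an\sum_s\Psi(X_s)-Cb^2aT^2 .
\]
Adding the inequalities $\mathcal C_{I_s}(p+q_s)\le-b\,\mathcal S_{I_s}(p+q_s)$, we obtain
\[
\mathcal C_I(p)+a\Psi(X_n)\le-S\big(2T^{-1/2}-CT_lT^{-3/5}\big)\le-ST^{-1/2}.
\]
This is the first part of \eqref{claim}. Since $|\mathcal C_I(p)|\le CS$, it also gives $\Psi(X_n)\le CT^{8/5}$, which is the second.

\emph{Conclusion.} We play the first $1$-block, then the remaining $1$-blocks of the first $2$-block, then the remaining $2$-blocks of the first $3$-block, and so on, each as in \eqref{claim}. The $L^{10}$ bound then holds for all $l$-blocks, $l\ge1$, except possibly the first one of each length.

For such a block of length $T$, the function $|\mu_I|$ is $CT^2$-Lipschitz. Its maximum $h$ therefore satisfies $h^{11}\le CT^2T^8$. Given any long interval $I$, take the largest $l$ with $T_l^2\le|I|$, so that $T_l\ge|I|^{1/40}$. Splitting $I$ into $l$-blocks gives $|\mu_I|\le C|I|T_l^{-1/11}+CT_l\le C|I|^{1-\alpha}$.
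\end{proof}

\section{Steering the lattice by kicks}\label{sec:steer}

The \emph{core} is the set $\{\pm1,\pm2\}$. Its complement $\Gamma$ consists of two half-lines and the site $0$. For $n\in\Gamma$, let $\dep n\ge1$ be the distance to the core. We identify $\C^3$ with the vectors supported on the three \emph{ports} $-3,0,3$.

Divide time into the \emph{steps} $I_k=[(k-\frac12)\tau,(k+\frac12)\tau)\cap[0,\infty)$, $k\ge0$. For a measure or function $g$ of time, put
\[
\|g\|=\sup_k|g|(I_k),\qquad
[g]_\om=\sup_{I}\,(1+|I|)^{\alpha-1}\Big|\int_Ie^{i\om t}dg\Big|,\qquad
[g]=\sup_{|\om|\le10}[g]_\om ,
\]
where $I$ runs over all bounded intervals. For a vector $x$ and a vector of measures $f$, put
\[
|x|_*=\sup_n(K/\e)^{\dep n-1}|x_n|,\qquad \|f\|_*=\sup_n(K/\e)^{\dep n-1}\|f_n\| .
\]
Here $K$ is a large absolute constant. It is among the constants in \eqref{scales}, and $K\sqrt\e\le1$. We study the equation
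\begin{equation}\label{kicked}
\dot\xi=-iH_\Gamma\xi+i\mN(\xi)+u+f^0,\qquad
u=\kappa\sum_{k>D}c_k\,\delta_{k\tau},\qquad \xi(0)=0 .
\end{equation}
We choose the kicks $c_k$ from given $C_0$-admissible sets $O_k\subset\C^3$. The term $f^0$ is an error, which we learn only with a delay of $D$ steps.

\begin{proposition}\label{prop:steer}
Given $C_0$ and an integer $D\ge1$, there are $\theta,B,m_1>0$ with the following property. Let the potential be favorable on both half-lines, and let $0<m,\kappa\le m_1$. There is $\Phi:[0,\infty)\to\ell^2(\Gamma)$ with $\Phi(0)=0$ and
\begin{equation}\label{Phi}
\|\Phi(t)\|_{\ell^2}^2\le2m,\qquad \|\Phi(t)\|_{\ell^2}^2\ge m\ \text{ for large }t,\qquad
\lim_{t\to\infty}\Phi_n(t)=0\ \text{ for each }n .
\end{equation}
There is also a rule that selects $c_k\in O_k$, using only the sets $O_j$, $j\le k$, and the restrictions of $f^0,\xi$ to $I_0\cup\dots\cup I_{k-D-1}$, such that the following holds. If $\|f^0\|_*\le\theta\kappa/8$ on $[0,t]$, then
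\begin{equation}\label{track}
|\xi_n-\Phi_n|\le B\kappa\,\e^{3\dep n/4}\qquad\text{on }[0,t],\text{ for all }n\in\Gamma.
\end{equation}
\end{proposition}

The constants are chosen in the following order. First come the absolute constants $K,\lambda$, and $\e$. Then come $\theta\ll D^{-3}$, a small rate $\gamma_0$, a large $N_0$, and finally $B$ and $m_1$. We take $N_0$ so large that $\La_0$ exceeds every constant below that depends only on $\e,C_0,\theta,\gamma_0$. In $\La_{l-1}^{O(1)}$ the exponent is absolute and independent of $\lambda$, and we take $\lambda$ much larger than all such exponents.

Until Section \ref{sec:proofsteer} we work on one half-line, whose sites we label by $n=\dep n$.

\subsection{The reference motion}

Choose an increasing sequence of good levels $L$, so large that Lemma \ref{lem:chain} applies and $\kappa\La_{L-1}\ge1$. For each of them in turn, we run through the states $j=0,1,\dots,j_*,\dots,1,0$. We spend on each state an interval of time $J$, called a \emph{piece of level $L$}. The first piece and the piece with $j=j_*$ may have any length at least $\La_L$. The others have length $\La_L$. There are at most $\La_{l-1}^{18}$ pieces of level less than $l$.

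With $(E(t),\phi(t))$ the current state, set
\[
\Phi(t)=\exp\Big(-i\int_0^tE\Big)\phi(t).
\]
We choose the free lengths on the two half-lines so that, after some time, at least one half-line is always in a state $j_*$. We put $\Phi=0$ at the site $0$. Then \eqref{Phi} follows from (a) and (b).

On a piece of level $L$, the error of $\Phi$ as a solution is
\begin{equation}\label{referr}
\mE:=\dot\Phi+iH\Phi-i\mN(\Phi)=\mE^0-i\e\,\Phi_{N_{L+1}}\ee_{N_{L+1}+1}.
\end{equation}
The term $\mE^0$ is supported in $\B_L$ and contains the jumps. By (c), (d) and \eqref{scales}, $\|\mE^0\|_*\le\kappa/\La_0$.

Let $\Phi^l$ equal $\Phi$ on the pieces of level $l$, and zero at other times. For a piece $J$ of level $L$, let $\Phi_J$ be the uniformly rotating state that agrees with $\Phi$ on $J$, and put $\Phi_J^l=1_{l=L}\Phi_J$. The linearization of $i\mN$ at $\Phi$ is
\[
Q[\Phi]x=i(2|\Phi|^2x+\Phi^2\bar x).
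\]

\subsection{Filters}

Fix a piece, with state $(E,\phi)$ and level $L$. We pass to the frame that rotates with $\Phi_J$, and identify $\C$ with $\R^2$. For $|\om|\le6$, the quantity $[g]_\om$ in this frame is bounded by $C[g]$ in the original frame.

A \emph{filter} is a convolution with a real, possibly matrix-valued, measure $h$ on $[0,\infty)$. We identify it with its Laplace transform $F(z)$, and use the submultiplicative norm $\fn F=\int(1+\gamma_0t)^2d|h|$. The quantities $\|Fg\|/\|g\|$ and $[Fg]_\om/[g]_\om$ are at most twice the total variation of $h$. If $F$ is rational, bounded at infinity and without poles in $\Re z\ge0$, then Plancherel's theorem gives
\begin{equation}\label{H3}
\fn F\le|F(\infty)|+C\|F-F(\infty)\|_{H^3(i\R)} .
\end{equation}

On $\B_l$ consider the real linear operator
\[
A_l=-i(H_{\B_l}-E)+1_{l=L}\,Q[\phi],\qquad\|A_l\|\le6 .
\]
For $l\ne L$ it is skew-symmetric. For $l=L$, put $\mL_+=\mL_--2\phi^2$ and $\mathcal T=\mL_-^{1/2}\mL_+\mL_-^{1/2}$. Then
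\begin{gather}
A_L=\begin{pmatrix}0&\mL_-\\-\mL_+&0\end{pmatrix},\qquad
(z-A_L)^{-1}=(z+A_L)(z^2-A_L^2)^{-1},\notag\\
(z^2+\mL_-\mL_+)^{-1}=z^{-2}\big(1-\mL_-^{1/2}(z^2+\mathcal T)^{-1}\mL_-^{1/2}\mL_+\big),\label{bog}
\end{gather}
and the formula for $\mL_+\mL_-$ is the transposed one. Since $\mathcal T$ is symmetric, the nonzero poles of the resolvent are simple, and real or imaginary. The pole at zero has order at most four. The symmetric part of $A_L$ has trace norm at most $2m$. By Schur triangularization, the positive eigenvalues $\varsigma_j$ satisfy $\sum\varsigma_j\le2m$.

For $l\ge1$ let $\gamma_l=\La_{l-1}^{-50/\alpha}$, and define the scalar filters
\[
\Pi(z)=\Big(\frac z{z+\gamma_0}\Big)^{20}\prod_j\frac{z-\varsigma_j}{z+\varsigma_j},
\qquad
S_l(z)=\prod_{\substack{\om\in\R\\ i\om\in\spec A_l}}\frac{z-i\om}{z-i\om+\gamma_l}.
\]
The first removes the unstable and zero modes, and the second removes the resonant frequencies of $\B_l$. Put $R_l=(z-A_l)^{-1}S_l$.

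\begin{lemma}\label{lem:filters}
If $m$ is small, depending on $\gamma_0$, then:
\begin{itemize}
\item[(i)] $\fn\Pi+\fn{z(1-\Pi)}\le C$ with $C$ absolute, and $\|(1-\Pi)g\|\le C\gamma_0^\alpha(\|g\|+[g]_0)$;
\item[(ii)] $\fn{S_l}\le\La_{l-1}^{O(1)}$, and $\|(1-S_l)g\|\le\La_{l-1}^{-49}\max_{i\om\in\spec A_l}[g]_\om$;
\item[(iii)] the entries $(n,n')$ of $R_l$, $l\ne L$, and of $R_L\Pi$ are filters of norm at most $\La_{l-1}^{O(1)}\e^{|n-n'|}$.
\end{itemize}
\end{lemma}

\begin{proof}
An integration by parts gives, for $0<\gamma\le1$,
\begin{equation}\label{notch}
\Big|\gamma\int_0^te^{(i\om-\gamma)(t-s)}dg(s)\Big|
\le\gamma^2\int_0^\infty e^{-\gamma T}(1+T)^{1-\alpha}dT\,[g]_{-\om}\le C\gamma^\alpha[g]_{-\om}.
\end{equation}
Each factor of $S_l$ has total variation $2$, and there are at most $2N_{l+1}$ factors. Expanding $1-S_l$ as a telescoping sum, we get the second bound in (ii) from \eqref{notch} and \eqref{scales}. With the weight $(1+\gamma_lt)^2$ each factor has norm at most $6$, which gives the first bound.

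The same argument proves (i) for $\Pi_0=(z/(z+\gamma_0))^{20}$. On the imaginary axis the product over $j$ equals $e^{i\Psi(\om)}$, with $\Psi=2\sum\arctan(\varsigma_j/\om)$. We have $|\Psi^{(r)}|\le Cm|\om|^{-r-1}$ for $r\le3$, and the zero of $\Pi_0$ absorbs these singularities. By \eqref{H3},
\[
\fn{\Pi-\Pi_0}+\fn{z(\Pi-\Pi_0)}\le C(\gamma_0)m .
\]
This proves (i).

For (iii), let $R^0$ be the resolvent of $A^0=-i(H_{\B_l}-E)$, and $R$ that of $A_l$. Let $d$ be the minimum of $1$ and the distance from $z$ to $\spec A_l\cup\spec A^0\cup\{0\}$. For $|z|\le14$, \eqref{green} gives $|R^0(n,n')|\le\La_{l-1}d^{-4}\e^{|n-n'|}$. If $l=L$, then $\|R\|\le Cd^{-4}$ by \eqref{bog}, and
\[
R=R^0+R^0QR^0+R^0QRQR^0 .
\]
By (b), $\sum_j\e^{|n-j|}\phi_j^2\le\La_{L-1}^3\e^{\dist(n,W)}$. Moreover $\e^{-|W|}=\La_{L-1}^3$. In all cases, therefore,
\[
|R(n,n')|\le\La_{l-1}^{O(1)}d^{-12}\e^{|n-n'|}.
\]
Given $|\om|\le13$, let $r_0=\gamma_l/4$ if $l\neq L$, and $r_0=\min\{\gamma_l,|\om|\}/4$ if $l=L$. On the disc $|z-i\om|\le r_0$ the function $R_l$ is holomorphic and $|S_l|\le1$. On some concentric circle of radius between $r_0/2$ and $r_0$ we have $d\ge r_0/(CN_{l+1})$. Cauchy's formula gives
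\[
|\partial_z^rR_l(n,n')(i\om)|\le\La_{l-1}^{O(1)}r_0^{-12-r}\e^{|n-n'|},\qquad r\le3 .
\]
When $l=L$, the negative powers of $|\om|$ are absorbed by $\Pi$, whose $r$-th derivative is $O(|\om|^{20-2r})$. The factor $\Pi$ also cancels the poles at $0$ and at the $\varsigma_j$. For $|z|\ge12$, a Neumann series with the weights $\e^{\pm n}$ gives $|R(n,n')|\le C\e^{|n-n'|}/|z|$. Now (iii) follows from \eqref{H3}.
\end{proof}

\subsection{The linearized problem}

We solve the linearized equation, up to a small remainder, for two kinds of sources. Those of the first kind have sublinear Fourier integrals. Those of the second kind have $n$ derivatives at site $n$.

\begin{lemma}\label{lem:linear}
Let $C_2$ be an absolute constant, and let $C_1$ depend only on $C_0$. Given measures $g_n$, $n\ge1$, and $u_n$, $n\ge2$, put $v_1=0$ and $v_n=(1+\partial_t)^{-n}u_n$. There are $y$ and $r$, depending affinely and causally on these measures, such that $y$ starts from zero and
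\begin{equation}\label{lin}
(\partial_t+iH-Q[\Phi])y=\sum_n(g_n-v_n)\ee_n-\mE-r .
\end{equation}
If
\begin{equation}\label{hyp}
\|g_1\|+[g_1]\le C_1\kappa,\qquad
\|g_n\|+[g_n]+\|u_n\|\le C_2^n\theta\kappa(\e/K)^{n-1}\quad(n\ge2),
\end{equation}
then $\|r\|_*\le\theta\kappa/2$ and $\|y_n\|\le\La_0^{O(1)}\kappa\,\e^{3n/4}$.
\end{lemma}

\begin{proof}
We cut all the measures along the pieces. We treat the part in $J$ with the state of $J$, frozen for all later times.

\emph{Step 1: smooth sources.} Fix $J$ and use its frame. Let $u_1=0$, and put
\[
\Pi_n=1-(1-\Pi)^n,\qquad h_n=(1-\Pi)^n(g_n1_J)-(1+z-iE)^{-n}(u_n1_J).
\]
The source to be treated at site $n$ is $\Pi_n(g_n1_J)+h_n$, and $\Pi_n$ is a multiple of $\Pi$.

For the source $h_n\ee_n$ we look for a solution that vanishes at the sites $j\ge n$. The equations at the sites $n,n-1,\dots,2$ determine in turn its values at $n-1,n-2,\dots,1$, and a defect is left at site $1$. The value at $j$ is a polynomial in $z$ of degree less than $n$, applied to $h_n$, with coefficients bounded by $C^n\e^{j-n}$. The same holds for the defect, with $j=1$. By Lemma \ref{lem:filters}(i), for $j\le n$ the filters $z^j(1-\Pi)^n$ and $z^j(1+z-iE)^{-n}$ have norm at most $C^n$. Summing over $n$, we get $x^0$ and $\tilde h$ such that, in the original frame,
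\begin{equation}\label{x0}
(\partial_t+iH-Q[\Phi_J])x^0=\sum_nh_n\ee_n-\tilde h\,\ee_1,\qquad\|x_n^0\|\le\La_0\kappa\e^n,
\end{equation}
and
\begin{equation}\label{htilde}
\|\tilde h\|\le CC_1\gamma_0^\alpha\kappa+\theta\kappa\sum_{n\ge2}(CC_2)^nK^{1-n}\le\theta\kappa/100 .
\end{equation}
This inequality fixes $K$, and $\gamma_0$ in terms of $\theta$.

\emph{Step 2: the other sources.} Define $x^l$, supported in $\B_l$, by $x^l=R_l\mathsf s^l$, where
\begin{align*}
\mathsf s^1&=\sum_{n\in\B_1}\Pi_n(g_n1_J)\ee_n,\\
\mathsf s^{l+1}&=\sum_{n\in\B_{l+1}\setminus\B_l}\Pi_n(g_n1_J)\ee_n
+i\e\big(x^l+1_{l=L}1_J\phi\big)_{N_{l+1}}\ee_{N_{l+1}+1}.
\end{align*}
Thus whatever leaks out of one box is a source for the next. On the half-line, in the original frame,
\begin{equation}\label{xl}
(\partial_t+iH-Q[\Phi^l_J])x^l=S_l\mathsf s^l-i\e\,x^l_{N_{l+1}}\ee_{N_{l+1}+1}.
\end{equation}
Every term of $\mathsf s^L$ contains the scalar factor $\Pi$, so Lemma \ref{lem:filters}(iii) applies at every level. Relative to the weights $\e^n$, the levels before $l$ amplify a source by at most $\prod_{l'<l}\La_{l'-1}^{O(1)}\le\La_{l-1}$.

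The leak of $\phi$ has size at most $\La_L^4\e^n\le\kappa\La_L^5\e^n$. If $\phi\neq0$, then either $|J|=\La_L$ or (e) holds. In both cases $[1_J]_\om\le2\La_{l-1}^6$ whenever $l>L$ and $i\om\in\spec A_l$. Consequently
\[
\|\mathsf s^l_n\|+\max_{i\om\in\spec A_l}[\mathsf s^l_n]_\om\le\kappa\La_{l-1}^{15}\e^n .
\]
For $l\ge2$ the source $\mathsf s^l$ is supported in $n>N_l$. Lemma \ref{lem:filters} now gives
\begin{gather}
\|(1-S_l)\mathsf s_n^l\|\le\kappa\La_{l-1}^{-34}\e^n,\label{res}\\
\|x^1_n\|\le\kappa\La_0^{O(1)}\e^n,\qquad
\|x^l_n\|\le\kappa\La_{l-1}^{O(1)}\e^{\max\{n,\,2N_l-n\}}\quad(l\ge2).\label{xbound}
\end{gather}

\emph{Step 3: summation over the pieces.} Every signal above is obtained by filtering inputs supported in $J$. Suppose that its norm is at most $b$, and that the filter norms times the input norms add up to at most $b'$. On a step at distance $T$ after $J$, its mass is then at most $C(\gamma_0T)^{-2}b'$. The pieces of level at least $l$ have length at least $\La_l$. Hence, for any $l\ge1$, the sum of these signals over $J$ has norm at most
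\begin{equation}\label{sum}
\La_{l-1}^{19}\,b+\La_{l-1}\La_l^{-2}\,b' .
\end{equation}
For $l=1$ the first term can be replaced by $3b$.

Let $y=\sum_J\sum_{l\ge0}x^l$. Since $\max\{n,2N_l-n\}\ge\frac34n+\frac14N_l$, the bound on $y$ follows from \eqref{x0}, \eqref{xbound} and \eqref{sum}. Adding \eqref{x0} and \eqref{xl}, and using \eqref{referr}, we get \eqref{lin} with
\[
r=-\mE^0+\sum_J\Big(\tilde h\,\ee_1+\sum_{l\ge1}\Big[(1-S_l)\mathsf s^l
+(Q[\Phi^l]-Q[\Phi_J^l])(x^0+x^l)+\sum_{l'\ne l}Q[\Phi^{l'}]x^l\Big]\Big).
\]

\emph{Step 4: the remainder.} By \eqref{htilde} and \eqref{sum}, the terms $\tilde h$ contribute at most $\theta\kappa/10$. The bracket with index $l$ is supported in $\B_l$, where $K^n\le\La_{l-1}$. By \eqref{res}, its first term, summed over $J$, is at most $2\kappa\La_{l-1}^{-15}\e^n$.

In the second term the coefficient vanishes, from the start of $J$ on, if the level of $J$ exceeds $l$. Otherwise it is $O(\La_l^{-1})$ until a time $\La_l$ after the end of $J$. This follows from (d), and from the fact that the first and last pieces of level $l$ carry the zero state. After that time we use the decay from Step 3. The sum over $J$ is thus at most $\kappa\La_{l-1}^{O(1)}\La_l^{-1}\e^n$.

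The third term obeys the same bound. At each time only one $\Phi^{l'}$ is nonzero. If $l'>l$, then (b) gives $|\Phi^{l'}_n|\le\La_{l'-1}\La_{l'}^{-1}$ on $\B_l$. If $l'<l$, we combine $|\Phi_n^{l'}|^2\le\La_{l-1}^8\e^{2n}$ with the factor $\e^{2N_l-n}$ in \eqref{xbound}.

Altogether $\|r\|_*\le\theta\kappa/10+C\kappa/\La_0\le\theta\kappa/2$.
\end{proof}

The lemma also holds for the component $\{0\}$ of $\Gamma$. There we take $y=(\partial_t+iV_0+\gamma_0)^{-1}g_1$ and $r=\gamma_0y$, and use \eqref{notch}.

\subsection{Proof of Proposition \ref{prop:steer}}\label{sec:proofsteer}

Let $\tilde y_n$ be the nearest point to $\xi_n-\Phi_n$ in the disc of radius $B\kappa\e^{3\dep n/4}$, and put
\[
\mathcal R=i\mN(\Phi+\tilde y)-i\mN(\Phi)-Q[\Phi]\tilde y .
\]
For $m_1$ small, $\|\mathcal R\|_*\le CB^2\kappa^2\le\theta\kappa/8$. We shall construct, step by step, a vector of measures $f$ with $\|f\|_*\le\theta\kappa$. This $f$ will be our opponent in one game at the ports, and in one auxiliary game at each other site.

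At the ports we choose $c_k$ by Lemma \ref{lem:game}, against
\[
m_k(\om)=\kappa^{-1}\int_{I_{k-D}}e^{i\om(t-k\tau)}\,d(f_{-3},f_0,f_3).
\]
These moves are allowed if $\theta\ll\theta_0D^{-3}$. On each component of $\Gamma$, labelled by $n=\dep n$, put $g_1=u+f_1$. The Fourier integral of $g_1$ over an interval differs from a sum $\kappa\sum\mu_k$ by $O((C_0+D\theta)\kappa)$. This gives the first bound in \eqref{hyp}.

At a site $n\ge2$ we play with the set $\{\pm1,\pm i\}$ and moves $c_{n,k}$, against
\[
m_{n,k}(\om)=a_n^{-1}(1-i\om)^n\int_{I_k}e^{i\om(t-k\tau)}df_n,\qquad a_n=C^n\theta\kappa(\e/K)^{n-1}.
\]
These moves are allowed if $C$ is a large absolute constant. Put $u_n=a_n\sum_kc_{n,k}\delta_{k\tau}$ and $g_n=v_n+f_n$. The kernel of $(1+\partial_t)^{-n}$ is a probability density with mean $n$ and Fourier transform $(1-i\om)^{-n}$. Therefore
\[
\int_Ie^{i\om t}dg_n=a_n(1-i\om)^{-n}\sum_{k\tau\in I}e^{ik\tau\om}(c_{n,k}+m_{n,k})+O(na_n).
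\]
This gives the second bound in \eqref{hyp}, with an absolute $C_2$ that does not depend on $K$.

By construction $\sum(g_n-v_n)\ee_n=u+f$. We define $f$ by the equation
\begin{equation}\label{loop}
f=f^0+\mathcal R+r .
\end{equation}
Suppose it has been solved before $I_k$. Then the moves on $I_k$ are determined. For every continuation of $f$ to $I_k$ with $\|f\|_*\le\theta\kappa$, the bounds \eqref{hyp} hold up to the end of $I_k$. By Lemma \ref{lem:linear} and causality, the right side of \eqref{loop} on $I_k$ has norm at most $3\theta\kappa/4$. It is affine in $f|_{I_k}$, so its linear part has norm at most $3/4$. Thus \eqref{loop} has a unique solution in the ball on $I_k$. The same applies to an initial part of $I_k$.

Now \eqref{lin} reads
\[
(\partial_t+iH-Q[\Phi])y=u+f^0+\mathcal R-\mE .
\]
We have $\sup|y_n|\le C(\|y_n\|+\|\dot y_n\|)$. Bounding $\dot y_n$ by this equation, we get $|y_n|\le B\kappa\e^{3\dep n/4}$ for a suitable $B=\La_0^{O(1)}$. The function $\xi-\Phi$ solves the same equation, with $\xi-\Phi$ in place of $\tilde y$. Since $y_n$ lies in the disc, $|\xi_n-\Phi_n-\tilde y_n|\le|\xi_n-\Phi_n-y_n|$. Gronwall's inequality in $\ell^2$ gives $\xi-\Phi=y$. \qed

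\section{Symbolic dynamics for the core}\label{sec:core}

From now on $\e$ is fixed and $M$ is a large parameter. Constants may depend on $\e$, but not on $M$ or $V$, and $o(1)$ refers to $M\to\infty$. We assume that
\begin{equation}\label{Vcore}
|V_j|\le M^{-10},\qquad j=\pm1,\pm2 .
\end{equation}

\subsection{Rescaling and the isolated dimer}

Put
\[
\nu=2\sqrt{\e M},\qquad\eta=\nu/M,\qquad s=\nu t,\qquad\psi_n=\sqrt M e^{iMt}a_n .
\]
On the core write $a_j=\sqrt{1+\eta P_j}\,e^{i\vartheta_j}$, and let $w=a|_\Gamma$. With primes for derivatives in $s$, equation \eqref{eq} becomes
\begin{gather}
\vartheta_j'=P_j+\frac\eta4\Re\frac{a_{j-1}+a_{j+1}}{a_j}-\frac{V_j}\nu,\qquad
P_j'=-\frac12\Im\big(\bar a_j(a_{j-1}+a_{j+1})\big),\label{core}\\
w'=-\frac i\eta\big(w-\mN(w)\big)-\frac i\nu H_\Gamma w+\frac{i\eta}4\mathsf a,\qquad
\mathsf a=(a_{-2},\,a_{-1}+a_1,\,a_2)\in\C^3 .\label{w}
\end{gather}
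If we drop $w$ and the $V_j$, the core splits into the two \emph{dimers} $\{1,2\}$ and $\{-1,-2\}$. A dimer is integrable \cite{KC}. With mass $2M'$ it has the solutions
\begin{equation}\label{dimer}
\sqrt{M'}\,e^{i(M'+\e)t+i\vartheta_0}\big(\mathsf A(\zeta),\mathsf A(-\zeta)\big),\qquad
\mathsf A(\zeta)=\frac{1+i\mathsf g\zeta}{1-i\zeta},\qquad\zeta=\pm e^{\nu'(t-t_0)},
\end{equation}
where $\nu'=2\sqrt{\e(M'-\e)}$ and $\mathsf g=\exp(-2i\arcsin\sqrt{\e/M'})$. This is checked by substitution, using $iM'(\mathsf g-\bar{\mathsf g})=2\nu'$ and $\nu'(1-\mathsf g)=2i\e(1+\mathsf g)$. We call these solutions the two \emph{loops} with center $t_0$. They are homoclinic, up to a phase, to the \emph{saddle} $\zeta=0$. With $\mathsf h=\sech\nu'(t-t_0)$,
\begin{equation}\label{dimer2}
|\mathsf A(\zeta)|^2=1\pm\frac{\nu'}{M'}\mathsf h,\qquad
\Re\big(\overline{\mathsf A(\zeta)}\mathsf A(-\zeta)\big)=1-2\Big(1-\frac\e{M'}\Big)\mathsf h^2 .
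\end{equation}
Exactly one site of the dimer has a pole at $t_0+i\pi/(2\nu')$. The sign of $\zeta$ decides which one.

Let $\varpi\in[1,2]$ be a parameter. A \emph{model solution} is a solution of the two isolated dimers, with $M'=M\pm\nu\varpi/2$ on the right and on the left, in which one dimer is at its saddle and the other is on a loop or at its saddle.

\subsection{Reduction to two weakly coupled pendulums}

We first separate the part of $w$ that is forced by the core. Let $X(P,\vartheta,w)$ be the vector field \eqref{core}. Starting from zero, iterate forty times the map
\[
\mW\mapsto\frac{\eta^2}4\mathsf a+\mN(\mW)-\frac1MH_\Gamma\mW+i\eta\,d\mW\cdot X(P,\vartheta,\mW).
\]
Each iteration gains a power of $\eta$. We get a gauge equivariant, analytic function $\mW(P,\vartheta)=\frac{\eta^2}4\mathsf a+O(\eta^3)$, supported on a fixed finite set. As long as $P$ and $\Im\vartheta$ are bounded and $\|w\|_{\ell^2}\le\eta$,
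\begin{equation}\label{slave}
(w-\mW)'=-\frac i\eta(w-\mW)+O(\eta\|w-\mW\|_{\ell^2})+O(\eta^{30}),
\end{equation}
with the corresponding bounds for derivatives. Introduce the variables
\begin{gather*}
p_\pm=P_{\pm1}-P_{\pm2},\qquad q_\pm=\vartheta_{\pm1}-\vartheta_{\pm2},\qquad
\Delta=\tfrac12(P_1+P_2-P_{-1}-P_{-2}),\\
\varphi=\tfrac12(\vartheta_{-1}+\vartheta_{-2}),\qquad
\chi=\tfrac12(\vartheta_1+\vartheta_2)-\varphi,\qquad
\tilde w=e^{-i\varphi}(w-\mW),
\end{gather*}
with $q_\pm$ modulo $4\pi$ and $\chi$ modulo $2\pi$. Write $\mathbf z=(p_\pm,q_\pm)$. The angle $\varphi$ does not enter the other equations. The quantities
\[
\sum_jP_j+\frac{\|w\|_{\ell^2}^2}\eta,\qquad
\frac12\sum_jP_j^2+\frac12\sum_n\Re(\bar a_na_{n+1})
+\sum_{n\in\Gamma}\frac{|w_n|^4-2|w_n|^2}{2\eta^2}-\sum_n\frac{V_n|a_n|^2}{4\e}
\]
are conserved. We fix them at the values they take on the model solutions, with $w=0$ and $V=0$. When $\sum P_j=0$, the second is $\frac12\Delta^2+\frac12\sum_\pm(\frac12p_\pm^2+\cos q_\pm)+O(\eta)$. So, near the model solutions and for $\|\tilde w\|_{\ell^2}\le2\eta^{20}$, they determine $\sum P_j$ and $\Delta\approx\varpi$ as functions of $(\mathbf z,\chi,\tilde w)$ with bounded first derivatives.

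Since $\chi'=\Delta+O(\eta)$, we can use $\chi$ as time. Setting $\tilde w=0$ in the equation for $\mathbf z$, we get a periodic \emph{reduced system} in dimension four,
\begin{equation}\label{reduced}
\frac{d\mathbf z}{d\chi}=Z^0(\mathbf z)+\eta^2Z^1(\mathbf z,\chi).
\end{equation}
The field $Z^0$ comes from the isolated dimers. As $\eta\to0$, it tends to the two pendulums $q_\pm'=p_\pm$, $p'_\pm=\sin q_\pm$, divided by $\Delta$. The coupling passes through $\mW_0$. Up to $O(\eta)$ and a multiple of $Z^0$, the only components of $Z^1$ are
\[
\pm\frac1{8\Delta}\sin\Big(\chi+\frac{q_+-q_-}2\Big)\qquad\text{in the equations for }p_\pm .
\]
The four saddles $q_\pm\in\{0,2\pi\}$ persist as hyperbolic periodic orbits, which all represent the same motion of the core. During one period, the phase $Mt+\varphi$ increases by $2\pi/(\eta\varpi)+O(1)$, continuously in $\varpi$. We choose $\varpi$ so that
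\begin{equation}\label{quarter}
\text{this increment equals }\pi/2\text{ modulo }2\pi .
\end{equation}

\subsection{Transverse connections}

Let $\mathcal F$ be the period map of \eqref{reduced}.

\begin{lemma}\label{lem:melnikov}
Each of the four loops leaving a saddle is $O(\eta^2)$-close to a transverse heteroclinic orbit $(\mathbf z_j)_{j\in\Z}$ of $\mathcal F$. The operator $y\mapsto(y_{j+1}-d\mathcal F(\mathbf z_j)y_j)_j$ has an inverse on bounded sequences, with kernel bounded by $C\eta^{-2}e^{-c|j-j'|}$.
\end{lemma}

\begin{proof}
We use Melnikov's theorem in the form of Palmer \cite{Pa}. Suppose that a connection between hyperbolic equilibria has a variational equation with only one bounded solution, up to scalars. Consider the integral of a periodic perturbation against the bounded solution of the adjoint equation, as a function of the phase. If it has a simple zero, then a perturbation of size $\mu$ has a transverse connection at distance $O(\mu)$. The splitting equals $\mu$ times this function, up to $O(\mu^2)$ in $C^1$. All constants are uniform in our case, because $Z^0$ and $Z^1$ converge as $\eta\to0$.

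The hypothesis on the variational equation holds because the idle pendulum is at a hyperbolic point. The adjoint solution is the differential of the energy of the moving dimer. In the limit its loop is $q=\pm4\arctan e^s$, with $e^{iq/2}=-\tanh s\pm i\sech s$. The Melnikov function is therefore, up to $O(\eta)$, a sinusoid in the phase. Its amplitude is a nonzero multiple of
\[
\Big|\int_\R\sech s\,(-\tanh s\pm i\sech s)\,e^{i\varpi s}ds\Big|
=\pi\varpi\Big|\frac1{\sinh(\pi\varpi/2)}\mp\frac1{\cosh(\pi\varpi/2)}\Big|\ge c .
\]
So it has simple zeros, and the invariant manifolds meet at an angle at least $c\eta^2$. The linearized equation has exponential dichotomies on both half-axes, with uniform constants. Matching them at $j=0$ costs the inverse of this angle, which gives the bound on the kernel.
\end{proof}

\subsection{Itineraries for the full equation}

By \eqref{slave}, the return map of the full equation to $\chi=0$ has the form
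\[
(\mathbf z,\tilde w)\mapsto\big(\mathcal F(\mathbf z)+\mathcal A(\mathbf z,\tilde w),\ \mathcal B(\mathbf z,\tilde w)\big).
\]
The fast rotation of $\tilde w$ is an isometry, and its angle has derivatives $O(\eta^{-1})$. Hence, for $\|\tilde w\|_{\ell^2}\le\eta^{20}$,
\begin{equation}\label{return}
|\mathcal A|\le C\eta^{20},\qquad
\|\partial_{\mathbf z}\mathcal A\|+\|\partial_{\mathbf z}\mathcal B\|\le C\eta^{19},\qquad
\|\partial_{\tilde w}\mathcal A\|\le C,\qquad\|\partial_{\tilde w}\mathcal B\|\le1+C\eta .
\end{equation}
The \emph{truncated map} is obtained by composing $\mathcal B$ with the nearest point projection onto the ball of radius $\eta^{20}$. Along its orbits we define $t$ and $\varphi$ by adding their increments, starting from zero.

Fix one periodic point. An \emph{itinerary} is a finite, possibly empty, chain of connections from Lemma \ref{lem:melnikov} that starts at this point. The connections are centered at positive indices, at distance at least $3\eta^{-1/2}$ from each other and from zero. The \emph{pseudo-orbit} $(\mathbf z^0_j)_{j\in\Z}$ follows each connection within $\eta^{-1/2}$ indices of its center, and stays at the periodic points otherwise.

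\begin{lemma}\label{lem:shadow}
For every itinerary and every $\|\tilde w_0\|_{\ell^2}\le\eta^{20}$, the truncated map has an orbit $(\mathbf z_j,\tilde w_j)_{j\ge0}$ with $|\mathbf z_j-\mathbf z_j^0|\le\eta^{10}$, depending continuously on $\tilde w_0$. If two pseudo-orbits agree for $j\le j'$, then the values of $\mathbf z,\tilde w,t,\varphi$ on the two orbits at an index $j\le j'$ differ by at most $\eta^{-C}e^{-c(j'-j)}$.
\end{lemma}

\begin{proof}
Let $\mathcal Dy=(y_{j+1}-d\mathcal F(\mathbf z^0_j)y_j)_j$. For each column, take the kernel that belongs to the nearest connection, or to the periodic point if there is none. This gives a right inverse of $\mathcal D$ up to an error $\eta^{-C}e^{-c\eta^{-1/2}}$, in a norm with exponential off-diagonal weight. The same construction by rows gives an approximate left inverse. So $\mathcal D^{-1}$ exists and has a kernel bounded by $C\eta^{-2}e^{-2c|j-j'|}$, for a new $c>0$.

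Given $\mathbf z=\mathbf z^0+y$, compute $\tilde w_j$ forward from $\tilde w_0$. We solve
\[
(\mathcal Dy)_j=\mathcal F(\mathbf z_j^0+y_j)-\mathbf z^0_{j+1}-d\mathcal F(\mathbf z_j^0)y_j+1_{j\ge0}\,\mathcal A(\mathbf z_j,\tilde w_j).
\]
If $\sup|y_j|\le\eta^{10}$, the right side is $O(\eta^{20})$, so $\mathcal D^{-1}$ maps it into the same set. In the norm $\sup e^{-c\max\{j,0\}}|y_j|$, the map $y\mapsto\tilde w$ has Lipschitz constant $C\eta^{19}$, by \eqref{return}. The right side then has Lipschitz constant $C\eta^{10}$, and we have a contraction.

The difference of two orbits, cut off after $j'$, satisfies the corresponding difference equation with a bounded defect at $j'$. The same weighted estimate bounds it by $C\eta^{-2}e^{-c(j'-j)}$. The bound for $\tilde w$ follows. The increments of $t$ and $\varphi$ are Lipschitz in $(\mathbf z,\tilde w)$, which gives the remaining bounds.
\end{proof}

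The initial point of such an orbit defines a solution of \eqref{eq}. We say that it \emph{follows its itinerary} as long as the projection has not acted. In that case, its core is at each time $O(\eta^2)$-close to a model solution, in the variables $(P,\vartheta)$. At distance at least $(\log M)^2/\nu$ from the centers of the loops, this model solution can be taken to be the pair of saddles. Within $2/\nu$ of a center, one model solution serves for the whole interval. We fix it once for each connection, up to the time shift and the rotation prescribed by $t$ and $Mt+\varphi$ at the central index.

\subsection{The available kicks}

Let $K_1$ be a large absolute constant, and put
\begin{equation}\label{kappa}
\sigma=\frac1\nu\Big(\frac\pi2-K_1\eta\Big),\qquad
\kappa=\frac{\e\sqrt M}\nu e^{-M\sigma}=\frac{\eta\sqrt M}4e^{-M\sigma}.
\end{equation}
Note that $M\sigma=O(1/\eta)=O(\sqrt M)$. Since $\nu'/\nu=1+O(\eta)$, the poles of the model solutions lie above the line $\Im t=\sigma$, at a distance comparable to $K_1/M$. The \emph{kick} of a loop with center $t_0$ is the vector
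\begin{equation}\label{kick}
c=\frac{i\e\sqrt M}\kappa\int_{|t-t_0|\le1/\nu}e^{iM(t+i\sigma)}\,\mathsf a(t+i\sigma)\,dt\in\C^3,
\end{equation}
computed on its model solution.

We use itineraries whose loops have centers $k\tau+O(1/\nu)$, for $k=D+1,D+2,\dots$ Suppose that the loops before the $k$-th have been chosen. Let $j$ be the first index at which the corresponding orbit has $t\ge k\tau$. We may append any of the four connections, centered at $j$, $j+1$, $j+2$ or $j+3$. The spacing condition holds, because a step contains about $1/\eta$ periods. Let $O_k$ be the set of the sixteen resulting kicks.

\begin{lemma}\label{lem:options}
The set $O_k$ is $C_0$-admissible, with $C_0$ independent of $M$, $D$ and $k$.
\end{lemma}

\begin{proof}
Move the contour in \eqref{kick} up by $1/\nu$. The other three sides of the rectangle contribute $O(\eta)$. The only pole inside is that of one core site, and in the variable $\nu'(t-t_0)$ the residue of $\mathsf A$ is $-(1+\mathsf g)=-2+O(\eta)$. At the pole the exponential factor has modulus $e^{-M\sigma}e^{-K_1+O(1)}$. Thus, up to $O(\eta)$, the kick is supported at the port next to that site, and its modulus lies between two positive absolute constants. The four connections reach all three ports.

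Now fix the connection. By Lemma \ref{lem:shadow}, the four orbits agree up to $O(\eta^{10})$ at about $2\eta^{-1/2}$ indices before $j$. From there they follow the same connection after $0,1,2,3$ additional periods. The error in $Mt+\varphi$ is $O(\eta^9)$ per period. By \eqref{quarter}, the four kicks are $c,ic,-c,-ic$, up to $o(1)$. Given $y\in\C^3$, choose the port where $|y|$ is largest, and then the best of these four phases.
\end{proof}

\section{Approximation argument}\label{sec:approx}

We now show that the true equation on $\Gamma$ has the form \eqref{kicked}. We continue solutions to complex time, replacing $\overline{\psi(t)}$ by $\psi^*(t)=\overline{\psi(\bar t)}$. For $|\rho|\le\sigma$ put
\[
d=d(\rho)=\frac\pi2-\nu|\rho|\ge K_1\eta,\qquad
\|x\|_\circ=\big\|\big(\e^{-\min\{\dep n,M\}/2}x_n\big)_n\big\|_{\ell^2}.
\]
In this section $H$ means $H_\Gamma$. It is bounded in the norms $\|\cdot\|_\circ$ and $|\cdot|_*$, uniformly in $M$. A solution is \emph{regular at time $t$} if it follows its itinerary up to $t$, extends holomorphically along $t+i[-\sigma,\sigma]$, and satisfies
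\begin{equation}\label{reg}
\|w(t+i\rho)\|_\circ\le\eta^{1.9}/d(\rho),\qquad|\rho|\le\sigma .
\end{equation}

\subsection{Estimates in complex time}

\begin{lemma}\label{lem:corecomplex}
Let $(P,\vartheta)$ be $O(\eta^2)$-close to a model solution at time $t$, and let $w$ be any continuous function satisfying \eqref{reg}. Then the solution of \eqref{core} exists on $t+i[-\sigma,\sigma]$. There $|a_j|^{\pm1},|a_j^*|^{\pm1}\le C/d$, and $a_j$ differs from the model solution by a factor $1+O(\eta^{0.4})$. If $t$ is at distance at least $1/(2\nu)$ from the center of the model solution, or if the latter is the pair of saddles, then $a_j^{\pm1}$ and $P_j$ are bounded, and the error in $(P,\vartheta)$ is $O(\eta^{1.8})$.
\end{lemma}

\begin{proof}
By \eqref{dimer}, the model solution satisfies the stated bounds on $a_j$, and $|P_j|\le C/d$. In particular $|\eta P_j|\le C/K_1$. For one isolated dimer let $\mathsf r=\sqrt{(1+\eta P_1)(1+\eta P_2)}$, and let $\bar P,\bar\vartheta$ be the averages of $P_j,\vartheta_j$ over its two sites. Then
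\[
p'=\mathsf r\sin q,\qquad q'=p\Big(1-\frac{\eta^2\cos q}{4\mathsf r}\Big),\qquad
\bar P'=0,\qquad\bar\vartheta'=\bar P+\frac{\eta(1+\eta\bar P)}{4\mathsf r}\cos q .
\]
By \eqref{dimer2}, $|\mathsf r\cos q|\le(2+C/K_1)d^{-2}+C$. The terms with $w$ and $V_j$ add $O(\eta^{1.9}d^{-2})$ to $P'$, and $O(\eta^{1.9}d^{-1})$ to $\vartheta'$.

Write $\delta$ for differences from the model solution. Then $|\delta\bar P|\le C\eta^{1.9}/d$. Put $Y=\max\{|\delta q|,\,d\,|\delta p|/\sqrt2\}$. As long as $Y$ is small, its rate of growth with respect to $\nu|\rho|$ is at most
\[
\Big(\frac{\sqrt2+C/K_1+CY}d+C\Big)Y+\frac{C\eta^{1.9}}d
\le\Big(\frac3{2d}+C\Big)Y+\frac{C\eta^{1.9}}d .
\]
This fixes $K_1$. Hence $Y\le C\eta^{1.9}d^{-3/2}\le C\eta^{0.4}$. A further integration gives the same bound for $\delta\bar\vartheta$.

Away from the center, the model solution is bounded on the whole segment. The forcing is then $O(\eta^{1.9}/d)$, whose integral is $O(\eta^{1.8})$.
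\end{proof}

On $\Gamma$ write the equation as $\dot\psi=-iH\psi+F+F^{\rm far}$, with $F=F^{\rm core}+F^{\rm near}$ and
\[
F^{\rm core}=i\e\sqrt Me^{iMt}\mathsf a,\qquad
F_n^{\rm near}=i1_{\dep n\le M}\,\psi_n^2\psi_n^*,\qquad
F^{\rm far}_n=i1_{\dep n>M}\,\psi_n^2\psi_n^* .
\]
The \emph{low frequency part} of a regular solution is
\[
\lo(t)=\psi(t)|_\Gamma+i\int_0^\sigma e^{-\rho H}F(t+i\rho)\,d\rho .
\]
Since $\partial_\rho(e^{-\rho H}F)=ie^{-\rho H}(\partial_t+iH)F$, it satisfies
\begin{equation}\label{loeq}
(\partial_t+iH)\lo=e^{-\sigma H}F(t+i\sigma)+F^{\rm far}(t).
\end{equation}
Duhamel's formula on the vertical segment gives, on $\Gamma$,
\begin{equation}\label{vert}
\psi(t+i\rho)=e^{\rho H}\Big(\lo(t)-i\int_\rho^\sigma e^{-\rho'H}F(t+i\rho')d\rho'
+i\int_0^\rho e^{-\rho'H}F^{\rm far}(t+i\rho')d\rho'\Big).
\end{equation}

\begin{lemma}\label{lem:lattice}
Let a solution be regular at time $t$.
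\begin{itemize}
\item[(i)] We have $\|\lo(t)\|_\circ\le C\kappa\eta^{-0.1}$, $|\psi(t)-\lo(t)|_*\le M^C$, and
\[
\|w(t+i\rho)\|_\circ\le C\big(1+\kappa^{-1}\|\lo(t)\|_\circ\big)\eta^2/d .
\]
At distance at least $1/\nu$ from the centers of the loops, $\|w(t-i\sigma)\|_\circ\le C\eta^2$.
\item[(ii)] $\|\tilde w(t)\|_{\ell^2}\le\eta^{25}$.
\item[(iii)] Changes of $(P,\vartheta,w)$ at time $t$ of size at most $e^{-2C/\eta}$, with $w$ measured in $\|\cdot\|_\circ$, are amplified along the segment by at most $e^{C/\eta}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Recall that $|w(t+i\rho)|=M^{-1/2}e^{M\rho}|\psi(t+i\rho)|$. The last integral in \eqref{vert} is $O(\e^Me^{C\sqrt M})$, which is smaller than any power of $\kappa$. Taking $\rho=\sigma$ gives the bound on $\lo$. The next bound holds because $|F^{\rm near}_n|$ carries the factor $\e^{3\dep n/2}$.

In the estimate of $w$, the contribution of $\lo$ is at most
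\[
C\kappa^{-1}\|\lo\|_\circ\,\eta\,e^{-M(\sigma-\rho)},
\]
and $\eta e^{-M(\sigma-\rho)}\le C\eta^2/d$. That of $F$ is at most
\[
C\int_\rho^\sigma e^{-M(\rho'-\rho)}\big(|\mathsf a|+M\|w\|_\circ^2\|w^*\|_\circ\big)d\rho'\le C\eta^2/d(\rho).
\]
Here we used Lemma \ref{lem:corecomplex}, the bound $\|w\|_\circ\le\eta^{0.9}$, and $d(\rho)/d(\rho')\le1+M|\rho'-\rho|$. Away from the centers $\mathsf a$ is bounded, and the integral is $O(\eta^2)$.

(ii) Estimate \eqref{slave} holds for $|\Im s|\le1$, where its right side also involves $(w-\mW)^*$. Let $\mathsf m(r)$ be the supremum of $\|w-\mW\|_{\ell^2}$ over $|\Im s|\le r$ on the segment. The leading term of \eqref{slave} is contracting at rate $1/\eta$ as $\Im s$ decreases. Integrating downward over a length $1/100$ gives
\[
\mathsf m(r)\le C\eta^2\mathsf m(r+1/100)+C\eta^{30}.
\]
Twenty iterations give the claim.

(iii) Near the given solution, the vector field for $(P,\vartheta,w,w^*)$ has Lipschitz constant at most $C(d^{-2}+\eta^{-1})$. Its integral along the segment is $O(1/\eta)$.
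\end{proof}

\subsection{Construction of the initial datum}

\begin{lemma}\label{lem:initial}
There is $\tilde w_0$ for which the solution with empty itinerary is regular at time $0$ and satisfies $\lo(0)=0$.
\end{lemma}

\begin{proof}
Consider the closed convex set of pairs $(\tilde w_0,w)$, where $\|\tilde w_0\|_{\ell^2}\le\eta^{20}$ and $w:i[-\sigma,\sigma]\to\ell^2$ is continuous and satisfies \eqref{reg} with the larger weight $\e^{-\dep n/2}$.

Given such a pair, Lemma \ref{lem:shadow} provides the core at time $0$, and Lemma \ref{lem:corecomplex} continues it along the segment. Define $w^{\rm new}$ by the right side of \eqref{vert}, with $\lo=0$. Let $\tilde w_0^{\rm new}$ be the projection of $w^{\rm new}(0)-\mW$ onto the ball. The estimates in the proof of Lemma \ref{lem:lattice}(i) hold unchanged for the larger weight, so this continuous map preserves the set. Its image is precompact, because the functions $w^{\rm new}$ are equicontinuous and decay uniformly in $n$.

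By Schauder's theorem there is a fixed point. It solves \eqref{core} and \eqref{w} on the segment. The proof of Lemma \ref{lem:lattice}(ii) then shows that the projection does not act, so that $w(0)=\mW+\tilde w_0$.
\end{proof}

We fix this $\tilde w_0$. Let $\psi^{(k)}$ be the solution whose itinerary consists of the loops $D+1,\dots,k$, so that $\psi^{(D)}$ has the empty itinerary. Define
\[
\hat\psi=\psi^{(k+D)}\quad\text{on }I_k .
\]
Thus $\hat\psi$ is known on $I_0\cup\dots\cup I_{k-D-1}$ before the $k$-th loop is chosen. This is the delay allowed in Proposition \ref{prop:steer}.

Let $t_k$ be the right endpoint of $I_k$, and suppose that $\hat\psi$ is regular before $t_k$. By Lemma \ref{lem:lattice}(ii) and Lemma \ref{lem:shadow}, the orbit of $\psi^{(k+D+1)}$ has $\|\tilde w_j\|_{\ell^2}<\eta^{20}$ at all indices reached by time $t_k$. So it follows its itinerary up to $t_k$. At times $t\le t_k$, Lemma \ref{lem:shadow} bounds the difference between the cores of $\psi^{(k+D+1)}$ and $\psi^{(k+D)}$ by $\eta^{-C}e^{-c\nu(D+t_k-t)}$.

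On $\Gamma$, the difference of the two solutions solves a linear equation that is bounded in $|\cdot|_*$, uniformly in $M$, and forced at the ports. Its initial value comes only from $\mW$. Gronwall's inequality gives
\begin{equation}\label{diff}
|\psi^{(k+D+1)}(t)-\psi^{(k+D)}(t)|_*\le\eta^{-C}e^{-c\nu(D+t_k-t)},\qquad0\le t\le t_k .
\end{equation}
Since $\nu=4\e/\eta$, Lemma \ref{lem:lattice}(iii) lets us fix $D$, depending only on $\e$, with the following property:
\begin{equation}\label{jumps}
\text{at $t_k$, the jumps of $w(t+i\rho)$ in $\|\cdot\|_\circ$ and of $\lo$ in $|\cdot|_*$ are at most $\kappa^2$.}
\end{equation}

\subsection{The effective equation}

All quantities now refer to $\hat\psi$. Let $u=\kappa\sum_{k>D}c_k\delta_{k\tau}$, where $c_k$ is the kick of the $k$-th loop. Define $\varrho(t)\in\C^3$ and $\xi$ by
\[
\dot\varrho=-\varrho+F^{\rm core}(t+i\sigma)-u,\qquad\varrho(0)=0,\qquad
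\xi=\lo-e^{-\sigma H}\varrho .
\]

\begin{lemma}\label{lem:effective}
As long as $\hat\psi$ is regular, $|\varrho|\le C\kappa\log M$, and $\xi$ solves \eqref{kicked} with $\|f^0\|_*=o(\kappa)$. These bounds are uniform in time and in the itinerary.
\end{lemma}

\begin{proof}
By \eqref{kappa}, $F^{\rm core}(t+i\sigma)\,dt=i\kappa\,e^{is/\eta}\,\mathsf a(t+i\sigma)\,ds$. Consider one step.

Within $1/\nu$ of the center of the loop, $\int|\mathsf a|\,ds\le C\log M$. By Lemma \ref{lem:corecomplex} and \eqref{kick}, the integral of $F^{\rm core}$ over this window is $\kappa(c_k+o(1))$. Here we also use Lemma \ref{lem:shadow}, by which later loops change the $k$-th kick only by $o(1)$.

On the rest of the step, write $a_j=e^{\pm i\varpi s/2}\tilde a_j$, with the sign of $j$. By Lemma \ref{lem:corecomplex} and \eqref{core}, $\tilde a_j$ and $\tilde a_j'$ are bounded. Moreover $\tilde a_j'=O(\eta)$ outside an $s$-interval of length $2(\log M)^2$. A step has $s$-length $O(1/\eta)$. Integrating by parts, the integral of $F^{\rm core}$ over any interval outside the window is $O(\kappa\eta(\log M)^2)$.

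Thus the primitive of $F^{\rm core}-u$, taken from the start of $I_k$, is always $O(\kappa\log M)$, and it is $o(\kappa)$ for $|t-k\tau|\ge C/\nu$. Integrating by parts on each step in the formula for $\varrho$, we get $|\varrho|\le C\kappa\log M$ and $\|\varrho\|=o(\kappa)$.

By \eqref{loeq}, equation \eqref{kicked} holds with
\[
f^0=(e^{-\sigma H}-1)u+e^{-\sigma H}\big(F^{\rm near}(t+i\sigma)+(1-iH)\varrho\big)
+F^{\rm far}(t)-i\mN(\xi)+\text{jumps}.
\]
The terms with $u$ and $\varrho$ are $o(\kappa)$, since $\sigma\to0$. So are the jumps, by \eqref{jumps}. Next,
\[
|F^{\rm near}(t+i\sigma)|_*\le CM^{3/2}e^{-M\sigma}\|w(t+i\sigma)\|_\circ^2\|w(t-i\sigma)\|_\circ
\le C\kappa\eta^{-1.2}\|w(t-i\sigma)\|_\circ .
\]
Outside the window this is $O(\kappa\eta^{0.8})$, by Lemma \ref{lem:lattice}(i). Inside it is $O(\kappa\eta^{-0.3})$, for a time $O(\eta)$.

Finally, $\|\xi\|_\circ\le C\kappa\eta^{-0.1}$. So the part of $\mN(\xi)$ with $\dep n\le M$ is $O(\kappa^3\eta^{-0.3})$ in $|\cdot|_*$. For $\dep n>M$ we have $|F_n^{\rm far}-i\mN(\xi)_n|\le C\e^M|\hat\psi_n-\xi_n|$, which is $O(\e^MM^C)=o(\kappa)$ in $|\cdot|_*$.
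\end{proof}

\subsection{Back to the solutions of the lattice equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C_0$ from Lemma \ref{lem:options} and $D$ from \eqref{jumps}, and let $\theta,B,m_1$ be given by Proposition \ref{prop:steer}. None of them depends on $M$. Fix $M$ large, so that in particular $\kappa\le m_1$ and the error in Lemma \ref{lem:effective} is at most $\theta\kappa/8$. Then fix
\[
m=\min\{m_1,\ \e^M\kappa^2/2\},
\]
so that $\|\Phi(t)\|_\circ\le\kappa$. All these constants are deterministic.

Condition \eqref{Vcore} and the favorability of the two half-lines are independent events of positive probability. By ergodicity, almost every potential has a translate for which all three hold. The statement is invariant under translations, so we assume that $V$ itself has these properties.

We choose the loops by the rule of Proposition \ref{prop:steer}, applied to the sets $O_k$ of Lemma \ref{lem:options} and to $\xi,f^0$. We claim that $\hat\psi$ is regular for all $t\ge0$. It is regular at $t=0$, by Lemma \ref{lem:initial}. As long as it is regular, Lemma \ref{lem:effective} and \eqref{track} give $\|\lo\|_\circ\le C\kappa(B+\log M)$. Lemma \ref{lem:lattice} then gives
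\[
\|w(t+i\rho)\|_\circ\le C(B+\log M)\,\eta^2/d\le\tfrac12\eta^{1.9}/d,\qquad\|\tilde w\|_{\ell^2}\le\eta^{25}.
\]
Both conditions in the definition of regularity thus hold with room to spare. They persist inside a step by continuity, and from one step to the next by \eqref{jumps}. This proves the claim.

By \eqref{diff}, the initial data $\psi^{(k)}(0)$ converge. Let $\psi$ be the solution of \eqref{eq} with the limit datum. Summing \eqref{diff} gives $|\psi(t)-\hat\psi(t)|_*\le1$ for all $t\ge0$. By Lemmas \ref{lem:lattice} and \ref{lem:effective}, $|\hat\psi-\xi|_*\le M^C$. Together with \eqref{track}, this yields
\[
|\psi_n(t)-\Phi_n(t)|\le C(M)\,\e^{3|n|/4},\qquad t\ge0,\quad n\in\Gamma .
\]
Since $\Phi(0)=0$, the datum has the required decay. By \eqref{Phi}, for every $R'\ge\max\{R,2\}$,
\[
\liminf_{t\to\infty}\Big(\sum_{|n|>R}|\psi_n(t)|^2\Big)^{1/2}
\ge\liminf_{t\to\infty}\Big(\sum_{|n|>R'}|\psi_n(t)|^2\Big)^{1/2}
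\ge\sqrt m-C(M)\,\e^{3R'/4}.
\]
Letting $R'\to\infty$ gives \eqref{escape}. The $p$-th moment then has lower limit at least $mR^p$ for every $R$, so it tends to infinity.
\end{proof}

\end{document}
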